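\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Sym}{Sym}

\title[Large representations and Chern classes]{Large representations of projective groups: the inequality $c_2\le 2c_1^2$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
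We prove that a complex projective manifold with large fundamental group satisfies $c_2\le 2c_1^2$ against every product of nef classes. The constant is optimal in every dimension, and for surfaces this is the Severi inequality. The stronger inequality $c_2\le c_1^2$ holds unless the manifold has a nontrivial self-correspondence which fixes a divisor and is invisible to the fundamental group. We also show that $\Omega^1\otimes K$ is nef. The group is not assumed to be linear or residually finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-abelian Hodge theory gives a precise picture of the linear representations of the fundamental group of a projective manifold. A reductive representation has a Shafarevich morphism \cite{E04}. In the semisimple case its base is of general type after a finite \'etale cover \cite{Z96}. The universal covering is holomorphically convex when the group itself is linear \cite{EKPR}. Campana, Claudon and Eyssidieux \cite{CCE} extended these results to compact K\"ahler manifolds, and described linear Shafarevich varieties, up to finite covers and modifications, as torus fibrations over varieties of general type. Hodge theory also yields positivity properties of cotangent bundles and of Chern classes \cite{BKT,DW}.

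The essential property of a Shafarevich variety is that it carries a \emph{large} representation: the associated covering has no compact analytic subset of positive dimension \cite{Ca94,K95}. This notion makes sense for a homomorphism onto an arbitrary group, and it is now known to reach far beyond the linear theory. The universal covering of a manifold with large fundamental group need not be Stein \cite{OAI}, and a large fundamental group may have no nontrivial finite quotient and no nontrivial linear representation \cite{HW}. It is therefore natural to ask what largeness alone imposes on a variety. Our main result gives the optimal upper bound for the second Chern class.

\begin{thmi}\label{t1}
Let $X$ be a complex projective manifold of dimension $n\ge2$ admitting a large representation $\rho:\pi_1(X)\to\Gamma$, where $\Gamma$ is any group. Then
$$c_2(X)\cdot D_1\cdots D_{n-2}\ \le\ 2\,K_X^2\cdot D_1\cdots D_{n-2}$$
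for all nef divisors $D_1,\dots,D_{n-2}$.
\end{thmi}

Equality holds for smooth double covers of abelian varieties. When $K_X$ is ample, Theorem \ref{t1} and Yau's inequality \cite{Y} give
$$\frac{n}{2(n+1)}\ \le\ \frac{c_2(X)\cdot K_X^{n-2}}{K_X^n}\ \le\ 2,$$
and both bounds are attained by manifolds with large fundamental group.

For $n=2$, Noether's formula turns Theorem \ref{t1} into the Severi inequality $K_X^2\ge4\chi(\cO_X)$. For minimal surfaces of maximal Albanese dimension this inequality was proved by Manetti \cite{Ma} when $K_X$ is ample, and by Pardini \cite{P} in general. Reid \cite{R} conjectured that the fundamental group of a minimal surface of general type which violates it is finite or commensurable with that of a curve. In higher dimension, Barja \cite{Ba} and Zhang \cite{Zh} bounded $\chi(K_X)$ by the volume, again for maximal Albanese dimension. All these proofs use holomorphic $1$-forms or the multiplication maps of an abelian variety, neither of which is available here. For $n\ge3$ and arbitrary $D_i$, we know of no reference for Theorem \ref{t1} even when $\Gamma$ is abelian.

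The factor $2$ has a geometric cause, and it disappears when this cause is absent.

\begin{thmi}\label{t2}
Let $X$ and $\rho$ be as in Theorem \ref{t1}. At least one of the following holds.
\begin{enumerate}[(1)]
\item $c_2(X)\cdot D_1\cdots D_{n-2}\le K_X^2\cdot D_1\cdots D_{n-2}$ for all nef divisors $D_i$.
\item There are a normal projective variety $R$ and two distinct finite surjective morphisms $f,g:R\to X$ which coincide on a prime divisor $E\subset R$ and satisfy $\rho\circ f_*=\rho\circ g_*$ on $\pi_1(R,e)$ for $e\in E$.
\end{enumerate}
\end{thmi}

For surfaces, (1) reads $K_X^2\ge6\chi(\cO_X)$. Alternative (2) is excluded when $X$ has a finite and generically injective period map (Corollary \ref{period}).

The cotangent bundle of $X$ need not be nef. Our last theorem gives the optimal twist which makes it so.

\begin{thmi}\label{t3}
Let $X$ and $\rho$ be as in Theorem \ref{t1}. Then $\Omega^1_X\otimes K_X$ is nef.
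\end{thmi}

The proofs take place on $M=(Y\times Y)/\Gamma$, where $Y$ is the covering attached to $\rho$. This manifold contains $X$ as a diagonal $\Delta$ with conormal bundle $\Omega^1_X$. We enclose each infinitesimal neighbourhood of $\Delta$ in a compact subspace of $M$ on which a \emph{fixed} line bundle is acyclic. Largeness forces this subspace to be finite over $X$. Over a general surface in $X$, the first cohomology of the neighbourhoods of $\Delta$ is then controlled by the other components of the subspace. A Wronskian determinant which vanishes on none of these components shows that certain Euler characteristics increase, and Riemann--Roch concludes.

The study of a compact submanifold through $L^2$ sections on an infinite covering comes from the proof by Napier and Ramachandran \cite{NR} of Nori's weak Lefschetz theorem \cite{No}. The principle that largeness makes line bundles very positive on coverings goes back to Koll\'ar \cite{K95}; see also \cite{T,DD}. The divisor along which a correspondence meets the diagonal is also used in \cite{Sev}, for surfaces with birational Albanese morphism.

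Section 2 collects the basic properties of large representations and of $M$. Section 3 constructs the acyclic subspaces. Section 4 deals with jets and Wronskians, and proves Theorem \ref{t3}. Theorems \ref{t1} and \ref{t2} are proved in Section 5. Section 6 contains the examples and the application to period maps.

\medskip
\noindent\textbf{Remark.} We treat smooth projective varieties and large representations. Singular Shafarevich varieties, non-projective K\"ahler manifolds and generically large representations are not covered. In particular, Reid's conjecture is obtained here only for surfaces whose universal covering contains no compact curve.

\section{Large representations and the diagonal}

\subsection{Large representations}

Throughout, $X$ is a connected projective manifold of dimension $n\ge2$ and $\rho:\pi_1(X)\to\Gamma$ is a surjective homomorphism. We denote by $Y\to X$ the associated connected Galois covering, and we write $K=K_X$ and $\Omega=\Omega^1_X$. Bundles and metrics keep their names when pulled back to a covering.

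\begin{defi}
The representation $\rho$ is \emph{large} if every compact analytic subset of $Y$ is finite.
\end{defi}

Equivalently, the fundamental group of the normalization of every irreducible subvariety of positive dimension has infinite image in $\Gamma$. From now on $\rho$ is large. In particular $\Gamma$ is infinite and $X$ contains no rational curve.

\begin{lem}\label{miyaoka}
\begin{enumerate}[(1)]
\item $K$ is nef.
\item Let $H_1,\dots,H_{n-2}$ be ample line bundles. After replacing them by suitable very ample powers, the general complete intersection surface $S$ of members of the $|H_i|$ has the following property. If $G$ is an ample line bundle on $S$, if $j\ge0$, and if $\cF$ is a coherent quotient of $\Sym^j\Omega|_S\otimes K_S\otimes G$, then $H^2(S,\cF)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
As $X$ has no rational curve, (1) is Mori's theorem \cite{Mo}. Since $X$ is not uniruled, Miyaoka's generic semipositivity theorem \cite{Mi} says that $\Omega$ is nef on a general complete intersection curve cut out by suitable multiples of any $n-1$ ample divisors. So the general $S$ has a covering family of smooth curves $C$ on which $\Omega$ is nef. On such a curve $\Sym^j\Omega\otimes G$ is ample, and its dual has no nonzero section. The dual therefore has no nonzero section on $S$. Serre duality gives $H^2(S,\Sym^j\Omega\otimes K_S\otimes G)=0$, and $H^2$ is right exact on a surface.
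\end{proof}

When $n=2$, it is understood that $S=X$.

\subsection{The manifold $M$}

Let $M=(Y\times Y)/\Gamma$, for the diagonal action. It is an infinite connected covering of $X\times X$, in general not Galois. Let $p,q:M\to X$ be the two projections. Their fibres are isomorphic to $Y$.

The diagonal of $Y\times Y$ descends to a compact submanifold $\Delta\subset M$, which we identify with $X$. It is a connected component of the inverse image of the diagonal of $X\times X$. With a base point on $\Delta$, we have
\begin{equation}\label{pi1}
\pi_1(M)=\{(\alpha,\beta)\in\pi_1(X)\times\pi_1(X)\ :\ \rho(\alpha)=\rho(\beta)\}.
\end{equation}

For a closed submanifold $T$ of a complex manifold, $T_k$ denotes the subspace defined by the ideal $\cI_T^k$. The sheaf $\cO_{\Delta_k}$ is locally free over $\cO_X$ via $p$. It has a filtration with graded pieces $\Sym^j\Omega$, $0\le j<k$.

\begin{lem}\label{finite}
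Let $Z\subset M$ be a compact analytic subspace. Then $p|_Z$ and $q|_Z$ are finite. In particular $Z$ is a projective scheme of dimension at most $n$.
\end{lem}

\begin{proof}
These maps are proper, and their fibres are compact analytic subsets of $Y$.
\end{proof}

\section{Acyclic compact subspaces of infinite coverings}

In this section $(V,\omega)$ is any connected projective manifold of dimension $m$ with a K\"ahler metric. Largeness plays no role. We use the following form of the $L^2$ existence theorem \cite[Th\'eor\`eme 5.1]{D82}. Let $W$ be a covering of $V$, so that $\omega$ is complete on $W$. Let $F$ be a line bundle on $W$ with a possibly singular hermitian metric whose curvature current is at least $\varepsilon\omega$, with $\varepsilon>0$. Then every $\bar\partial$-closed $L^2$ form of type $(0,i)$, $i\ge1$, with values in $K_W\otimes F$ is $\bar\partial$ of an $L^2$ form. The norm of the solution is at most $\varepsilon^{-1/2}$ times that of the given form.

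\subsection{Peak sections}

The following lemma is standard.

\begin{lem}\label{peak}
There are an ample hermitian line bundle $A$ on $V$, with $K_V\otimes A$ ample, and a constant $C$ with the following property. For every covering $\pi:W\to V$ and every $x\in W$, there is a holomorphic section $u$ of $A$ on $W$ such that $|u(x)|=1$, $\|u\|_{L^2}\le C$, and $u$ vanishes at the other points of $\pi^{-1}(\pi(x))$.
\end{lem}

\begin{proof}
By compactness, each $v\in V$ is the centre of a coordinate ball $U_v=\{|z|<1\}$ on which $\omega$ is comparable with the Euclidean metric, uniformly in $v$. Fix a cut-off function $\chi$ on the unit ball, with $0\le\chi\le1$ and $\chi=1$ near $0$. The functions $\psi_v=m\chi\log|z|^2\le0$ on $V$ satisfy $i\partial\bar\partial\psi_v\ge-C_0\omega$, with $C_0$ independent of $v$. Choose $A$ so positive that $K_V\otimes A$ is ample and $A\otimes K_V^{-1}$ has curvature at least $(C_0+1)\omega$.

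Let $v=\pi(x)$. On the component of $\pi^{-1}(U_v)$ containing $x$, take a holomorphic frame $e$ of $A$ with $|e(x)|=1$ and with uniformly bounded norm. Extend $\chi e$ by zero, and solve $\bar\partial w=\bar\partial(\chi e)$ with the weight $e^{-\pi^*\psi_v}$. Near each point of $\pi^{-1}(v)$ the section $w$ is holomorphic and the weight is not integrable, so $w$ vanishes at that point. Put $u=\chi e-w$.
\end{proof}

\subsection{The vanishing theorem}

The point of the next statement is that the line bundle does not depend on $k$.

\begin{prop}\label{acyclic}
Let $W\to V$ be an infinite connected covering, let $A$ be as in Lemma \ref{peak}, and put $B=K_V\otimes A^2$. For every compact complex submanifold $T\subset W$ and every $k\ge1$, there is a compact analytic subspace $Z\subset W$ containing $T_k$ such that, for every nef line bundle $P$ on $V$:
\begin{enumerate}[(1)]
\item $H^i(Z,B\otimes P)=0$ for all $i\ge1$;
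\item every element of $H^0(Z,B\otimes P)$ extends to an $L^2$ holomorphic section on $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of $L^2$ holomorphic sections of $A$ on $W$. Its Bergman function $\beta(x)=\sup_{\|s\|\le1}|s(x)|^2$ is bounded above by the mean value inequality, and $\beta\ge C^{-2}$ by Lemma \ref{peak}.

Let $\mathcal H'\subset\mathcal H$ be the closed subspace of sections vanishing on $T_{k+m}$. Since $T$ is compact, $\mathcal H'$ has finite codimension. Take an orthonormal basis $(s_j)$ of $\mathcal H'$ and an orthonormal basis $t_1,\dots,t_d$ of its orthogonal complement. Then
$$\sum_j|s_j|^2=\beta-\sum_{i=1}^d|t_i|^2 .$$
By the mean value inequality again, each $|t_i|$ tends to zero at infinity. Thus
$$\varphi=\log\sum_j|s_j|^2$$
is bounded above on $W$, and bounded outside a compact set. As $W$ is not compact, $\varphi\not\equiv-\infty$. Multiplying the metric of $A$ by $e^{-\varphi}$ gives a singular metric with semipositive curvature.

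Let $\cJ(\varphi)$ be the multiplier ideal of $\varphi$, which is coherent \cite{Na}, and let $Z$ be the subspace it defines. It is compact. By the Schwarz lemma, $e^{\varphi}=O(\operatorname{dist}(\cdot,T)^{2(k+m)})$ near $T$. The codimension of $T$ is at most $m$, so a holomorphic germ $h$ with $|h|^2e^{-\varphi}$ integrable vanishes to order at least $k$ along $T$. Hence $Z\supset T_k$.

Put $L=B\otimes P$. For $\psi=0$ or $\psi=\varphi$, let $\cF^i_\psi$ be the sheaf of $L$-valued $(0,i)$-forms $u$ such that $|u|^2e^{-\psi}$ and $|\bar\partial u|^2e^{-\psi}$ are locally integrable. The complex $\cF^\bullet_\psi$ is a fine resolution of $L\otimes\cJ(\psi)$ \cite[Chapter 5]{D12}. Let $\mathcal D^i_\psi\subset H^0(W,\cF^i_\psi)$ be the subspace on which both integrals over $W$ are finite. We have $L=K_V\otimes(A\otimes P)\otimes A$, and $A\otimes P$ is ample on $V$. The $L^2$ existence theorem therefore shows that $\mathcal D^\bullet_0$ and $\mathcal D^\bullet_\varphi$ are exact in positive degrees.

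Since $\varphi$ is bounded above, $\cF^\bullet_\varphi\subset\cF^\bullet_0$. The quotient complex is a fine resolution of $L\otimes\cO_Z$, and it is supported in a compact set. We claim that
$$0\To\mathcal D^\bullet_\varphi\To\mathcal D^\bullet_0\To H^0(W,\cF^\bullet_0/\cF^\bullet_\varphi)\To0$$
is exact. A partition of unity lifts any section of the quotient to a compactly supported form, which gives surjectivity. Exactness in the middle holds because $\varphi$ is bounded outside a compact set. The long exact sequence in cohomology gives (1) and (2).
\end{proof}

\section{Jets and Wronskians}

In this section $A$ and $B$ are the ample line bundles on $X$ given by Lemma \ref{peak} and Proposition \ref{acyclic} for $V=X$. We put
$$\mathcal V=H^0(M,p^*A\otimes q^*B),$$
and view its elements as $\Gamma$-invariant sections $\sigma(x,y)$ on $Y\times Y$. For $l\ge2$ let
$$r=\binom{n+l-1}{n},\qquad b=\binom{n+l-1}{n+1}.$$
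Thus $r$ is the number of $\beta\in\NN^n$ with $|\beta|<l$, and $b$ is the sum of any one coordinate over these $\beta$. We have
\begin{equation}\label{ratio}
\frac rb=\frac{n+1}{l-1}\To0\qquad\text{as }l\to\infty.
\end{equation}
The jet bundle $J^{l-1}B$ has rank $r$ and determinant $B^r\otimes K^b$.

\subsection{Separation of jets}

\begin{prop}\label{jets}
Let $x\in Y$, let $F\subset Y$ be finite, and let $l\ge1$. The map
$$\mathcal V\To A_x\otimes\bigoplus_{y\in F}(J^{l-1}B)_y$$
which takes the jets of $\sigma(x,\cdot)$ is surjective.
\end{prop}

\begin{proof}
Apply Proposition \ref{acyclic} to $W=Y$ and $T=F$. By largeness, the compact subspace $Z\supset F_l$ is finite. So $H^0(Z,B)\to H^0(F_l,B)$ is surjective, and any jets prescribed along $F$ are those of an $L^2$ holomorphic section $s$ of $B$ on $Y$.

Let $u$ be the section of $A$ given by Lemma \ref{peak} at $x$. The Poincar\'e series
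$$\sigma=\sum_{\gamma\in\Gamma}\gamma^*u\boxtimes\gamma^*s$$
converges locally uniformly on $Y\times Y$, by the Cauchy--Schwarz and mean value inequalities. It defines an element of $\mathcal V$. As $u(\gamma x)=0$ for $\gamma\ne1$, we have $\sigma(x,\cdot)=u(x)\otimes s$.
\end{proof}

\subsection{Nefness of $\Omega\otimes K$}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $c:C\to X$ be a morphism from a smooth projective curve, and let
$$0\To F\To c^*\Omega\To Q\To0$$
be exact, with $Q$ a line bundle. We have to show that $\deg Q+\deg c^*K\ge0$.

Let $\mathfrak m$ be the augmentation ideal of the sheaf of algebras $c^*J^{2l-1}\cO_X$, so that $\mathfrak m/\mathfrak m^2=c^*\Omega$. Let $\mathfrak a\subset\mathfrak m$ be the inverse image of $F$. In suitable local generators of $\mathfrak m$ we have $\mathfrak a=(z_1^2,z_2,\dots,z_n)$. Put
$$\mathcal E=c^*A\otimes\big(c^*J^{2l-1}B\,/\,\mathfrak a^l\,c^*J^{2l-1}B\big).$$
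By Proposition \ref{jets}, applied at the single point $y=x$, the bundle $A\otimes J^{2l-1}B$ is globally generated on $X$. Hence $\deg\mathcal E\ge0$.

A local basis of $\mathcal E$ is given by the monomials $z_1^{2\beta_1+\epsilon}z_2^{\beta_2}\cdots z_n^{\beta_n}$ with $|\beta|<l$ and $\epsilon\in\{0,1\}$. Filter $\mathcal E$ by the powers of $\mathfrak m$, and then by the powers of $F$. The graded pieces are $c^*(A\otimes B)\otimes Q^i\otimes\Sym^jF$, for $\lfloor i/2\rfloor+j<l$. Consequently
\begin{align*}
\deg\mathcal E&=(4b+r)\deg Q+2b\deg F+2r\deg c^*(A\otimes B)\\
&=2b\,(\deg Q+\deg c^*K)+r\,\big(\deg Q+2\deg c^*(A\otimes B)\big).
\end{align*}
Divide by $2b$ and use (\ref{ratio}).
\end{proof}

\subsection{The two-point Wronskian}

\begin{prop}\label{wronskian}
Let $l\ge2$ and let $\Sigma\subset M\setminus\Delta$ be countable. The line bundle
$$N=p^*(A^{2r}\otimes B^r\otimes K^b)\otimes q^*(B^r\otimes K^b)$$
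has a nonzero holomorphic section $\theta$ on $M$ which vanishes to order at least $2b$ along $\Delta$, and vanishes at no point of $\Sigma$.
\end{prop}

\begin{proof}
We may assume that $\Sigma$ is not empty. For $\sigma_1,\dots,\sigma_{2r}\in\mathcal V$, let $\theta(x,y)$ be the determinant of the linear map
$$\CC^{2r}\To A_x\otimes\big((J^{l-1}B)_x\oplus(J^{l-1}B)_y\big)$$
which sends the $i$-th basis vector to the jets of $\sigma_i(x,\cdot)$ at $x$ and at $y$. This defines a holomorphic section of $N$ on $M$.

If $x\ne y$, then $\theta(x,y)$ is a continuous polynomial function on the Fr\'echet space $\mathcal V^{2r}$. It is not identically zero, by Proposition \ref{jets}. By Baire's theorem we can choose the $\sigma_i$ so that $\theta$ has no zero on $\Sigma$.

To estimate the order along $\Delta$, fix $x$, local coordinates centred at $x$, and a local frame of $B$. It suffices to bound the order of $\theta(x,\cdot)$ on each line through $x$. After a linear change of coordinates, this line is $y=(t,0,\dots,0)$. Group the rows of the determinant according to the multi-index $\alpha\in\NN^{n-1}$ of the derivatives taken in the last $n-1$ variables. Put $\mu=l-|\alpha|\ge1$, and consider the row vector
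$$g(t)=\big(\partial^\alpha\sigma_i(x,(t,0,\dots,0))\big)_{1\le i\le2r}.$$
The rows belonging to $\alpha$ are $g^{(i)}(0)$ and $g^{(i)}(t)$, for $0\le i<\mu$. Modulo the first $\mu$ of them,
$$g^{(i)}(t)\equiv\sum_{j\ge\mu}g^{(j)}(0)\frac{t^{j-i}}{(j-i)!}.$$
Only distinct values of $j$ contribute to the exterior product of these $2\mu$ rows. Its order in $t$ is therefore at least
$$\sum_{j=\mu}^{2\mu-1}j-\sum_{i=0}^{\mu-1}i=\mu^2 .$$
Finally $\mu^2\ge2\sum_{i<\mu}i$. The sum of the right-hand side over all $\alpha$ is $2b$.
\end{proof}

\section{The inequalities for the second Chern class}

\subsection{Restriction to a very general surface}

By multilinearity and continuity, it is enough to prove the inequalities of Theorems \ref{t1} and \ref{t2} for very ample classes $H_1,\dots,H_{n-2}$ as in Lemma \ref{miyaoka}. We fix such classes and write $\mathbf H=H_1\cdots H_{n-2}$.

Apply Proposition \ref{acyclic} to the covering $M\to X\times X$ and to $T=\Delta$. We obtain a line bundle $B_0=K_{X\times X}\otimes A_0^2$, with $A_0$ ample, and compact subspaces
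$$\Delta_k\subset Z(k)\subset M\qquad(k\ge1).$$
We fix them once and for all. By Lemma \ref{finite}, they are projective schemes, finite over $X$. Put
$$L=B_0\otimes p^*(H_1\otimes\cdots\otimes H_{n-2}).$$
For a complete intersection surface $S$ of members of the $|H_i|$, let
$$Z_S(k)=Z(k)\cap p^{-1}(S),\qquad\Delta_{S,k}=\Delta_k\cap p^{-1}(S).$$
We identify $\Delta_{S,1}$ with $S$.

\begin{lem}\label{surface}
Let $S$ be very general and let $P$ be a nef line bundle on $X\times X$. Let $Z=Z_S(k)$, and let $I\subset\cO_Z$ be the ideal of $S$.
\begin{enumerate}[(1)]
\item $\dim Z=2$, and $H^i(Z,L\otimes P)=0$ for $i\ge1$.
\item If $j\ge0$ and $\cF$ is a coherent quotient of $(I^j/I^{j+1})\otimes L\otimes P$, then $H^2(Z,\cF)=0$.
\item For $1\le j\le k$ we have $H^2(\Delta_{S,j},L\otimes P)=0$, and the connecting map
$$H^1(\Delta_{S,j},L\otimes P)\To H^2(Z,I^j\otimes L\otimes P)$$
is an isomorphism.
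\end{enumerate}
\end{lem}

\begin{proof}
The scheme $Z$ is finite over $S$ and contains $S$, so it has dimension $2$. For very general $S$, the equations of $S$ form a regular sequence on every $\cO_{Z(k)}$. Their Koszul complex is a left resolution of $L\otimes P\otimes\cO_Z$. Its terms are direct sums of sheaves $B_0\otimes P'\otimes\cO_{Z(k)}$ with $P'$ nef, and these are acyclic. This proves (1).

The sheaf $I^j/I^{j+1}$ is a quotient of $\Sym^j\Omega|_S$. By adjunction,
$$(L\otimes P)|_S=K_S\otimes(K\otimes A_0^2\otimes P)|_S,$$
and the second factor is ample. So (2) follows from Lemma \ref{miyaoka}.

For $j\le k$ we have $\cO_Z/I^j=\cO_{\Delta_{S,j}}$, so (3) follows from (1).
\end{proof}

We shall also require $S$ to meet properly each member of a given countable family of subvarieties of $X$. This holds for very general $S$.

Put $s=(K^2-c_2(X))\cdot\mathbf H$. The bundle $\PP(\Omega|_S)$ of rank one quotients has dimension $n+1$. Its tautological class $\xi$ satisfies $\xi^{n+1}=s$, and $\xi^n\cdot G=K\cdot G\cdot\mathbf H$ for a line bundle $G$ on $X$. Riemann--Roch on $\PP(\Omega|_S)$ gives
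\begin{equation}\label{rr}
\chi(S,\Sym^j\Omega\otimes G)=s\,\frac{j^{n+1}}{(n+1)!}+(K\cdot G\cdot\mathbf H+c)\,\frac{j^n}{n!}+O(j^{n-1}),
\end{equation}
where the constant $c$ does not depend on $G$.

\subsection{Monotonicity of Euler characteristics}

\begin{prop}\label{key}
Let $N$ be a nef line bundle on $X\times X$, and let $\theta\in H^0(M,N)$ vanish to order exactly $a\ge1$ along $\Delta$. Suppose that $\theta$ vanishes identically on no $n$-dimensional irreducible component of any $Z(k)_{\mathrm{red}}$, other than $\Delta$. Then
$$a\,(c_2(X)-K^2)\cdot\mathbf H\ \le\ K\cdot N|_\Delta\cdot\mathbf H .$$
\end{prop}

\begin{proof}
The zero set of $\theta$ in $Z(k)$ is the union of $\Delta$ and of a subset of dimension at most $n-1$, which is finite over $X$. So for very general $S$, and for all $k$, the zero set of $\theta$ in $Z_S(k)$ is the union of $S$ and of a subset of dimension at most $1$. We may also assume that the leading term $\theta_0\in H^0(X,\Sym^a\Omega\otimes N|_\Delta)$ of $\theta$ is not identically zero on $S$.

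Fix $k\ge1$ and consider the multiplication map
\begin{equation}\label{mult}
\theta:\ L\otimes\cO_{\Delta_{S,k}}\To L\otimes N\otimes\cO_{\Delta_{S,k+a}} .
\end{equation}
On the graded pieces it is multiplication by $\theta_0$ in the symmetric algebra of $\Omega|_S$. Hence it is injective, and so it is injective on $H^0$. Both sheaves have zero $H^2$, by Lemma \ref{surface}(3).

We claim that (\ref{mult}) is surjective on $H^1$. Let $Z=Z_S(k+a)$, and let $I\subset\cO_Z$ be the ideal of $S$. The isomorphisms of Lemma \ref{surface}(3) are compatible with multiplication by $\theta$. So we must show that
$$\theta:\ H^2(Z,I^k\otimes L)\To H^2(Z,I^{k+a}\otimes L\otimes N)$$
is surjective. As $H^2$ is right exact on $Z$, it suffices to prove that $H^2(Z,\cC)=0$, where
$$\cC=\operatorname{Coker}\big(\theta:I^k\otimes L\To I^{k+a}\otimes L\otimes N\big).$$
This sheaf is supported on the zero set of $\theta$. Since $S$ is an irreducible component of $Z$, the ideal $I$ is nilpotent at the generic point of $S$. For $j$ large, the support of $I^j\cC$ therefore has dimension at most $1$, and $H^2(Z,I^j\cC)=0$. Moreover each $I^j\cC/I^{j+1}\cC$ is a quotient of $(I^{k+a+j}/I^{k+a+j+1})\otimes L\otimes N$, so it has zero $H^2$ by Lemma \ref{surface}(2). Descending induction on $j$ gives $H^2(Z,\cC)=0$, which proves the claim.

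It follows that, for every $k\ge1$,
$$\chi(\Delta_{S,k+a},L\otimes N)-\chi(\Delta_{S,k},L)\ge0 .$$
The left-hand side equals
\begin{multline*}
\sum_{j=k}^{k+a-1}\chi(S,\Sym^j\Omega\otimes L\otimes N)\\
+\sum_{j=0}^{k-1}\big(\chi(S,\Sym^j\Omega\otimes L\otimes N)-\chi(S,\Sym^j\Omega\otimes L)\big).
\end{multline*}
By (\ref{rr}), this is
$$\big(a\,s+K\cdot N|_\Delta\cdot\mathbf H\big)\frac{k^{n+1}}{(n+1)!}+O(k^n).$$
The coefficient of $k^{n+1}$ must be nonnegative.
\end{proof}

\subsection{The general inequality}

\begin{proof}[Proof of Theorem \ref{t1}]
On each $n$-dimensional irreducible component other than $\Delta$ of each $Z(k)_{\mathrm{red}}$, choose a point outside $\Delta$. Let $\Sigma$ be the resulting countable set. For $l\ge2$, let $\theta\in H^0(M,N)$ be given by Proposition \ref{wronskian}, and let $a\ge2b$ be its order along $\Delta$.

Since $K$ is nef, $N$ is nef on $X\times X$. In additive notation,
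$$N|_\Delta=2bK+2r(A+B),$$
and $K\cdot N|_\Delta\cdot\mathbf H\ge0$. Proposition \ref{key} yields
$$(c_2(X)-K^2)\cdot\mathbf H\ \le\ \frac{K\cdot N|_\Delta\cdot\mathbf H}{2b}\ =\ K^2\cdot\mathbf H+\frac rb\,K\cdot(A+B)\cdot\mathbf H .$$
The bundles $A$ and $B$ do not depend on $l$. Letting $l\to\infty$ and using (\ref{ratio}), we obtain $c_2(X)\cdot\mathbf H\le2K^2\cdot\mathbf H$.
\end{proof}

\subsection{The case without correspondences}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose first that $M$ contains an irreducible compact analytic subset $R_0\ne\Delta$ of dimension $n$ with $\dim(R_0\cap\Delta)=n-1$. Let $R$ be its normalization, and let $f,g:R\to X$ be induced by $p$ and $q$. By Lemma \ref{finite}, these maps are finite, hence surjective. They coincide on a prime divisor $E$ lying over $R_0\cap\Delta$, and (\ref{pi1}) gives $\rho\circ f_*=\rho\circ g_*$ on $\pi_1(R,e)$ for $e\in E$. If $f$ were equal to $g$, then $R_0$ would lie in the inverse image of the diagonal of $X\times X$. As $R_0$ is connected and meets $\Delta$, it would lie in $\Delta$. So $f\ne g$, and alternative (2) holds.

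Suppose now that there is no such $R_0$. Then every $n$-dimensional component of every $Z(k)$, other than $\Delta$, meets $\Delta$ in dimension at most $n-2$. For very general $S$ and all $k$, the two-dimensional components of $Z=Z_S(k)$ other than $S$ therefore meet $S$ in a finite set.

Let $Z'\subset Z$ be the union of these components, with the following scheme structure: $\cO_{Z'}$ is the image of $\cO_Z$ in the product of its local rings at their generic points. Since $\cO_{Z'}$ is a quotient of $\cO_Z$, we have $H^2(Z',L)=0$. Let $I\subset\cO_Z$ be the ideal of $S$. For $j$ large, the map $I^j\to\cO_{Z'}$ is an isomorphism at the generic point of every two-dimensional component of $Z$. Its kernel is thus supported in dimension at most $1$, and its cokernel is supported on the finite set $Z'\cap S$. Hence
$$H^2(Z,I^j\otimes L)\simeq H^2(Z',L)=0 .$$
By Lemma \ref{surface}(2) and descending induction on $j$, we get $H^2(Z,I^k\otimes L)=0$. By Lemma \ref{surface}(3), $H^1(\Delta_{S,k},L)=0$. It follows from (\ref{rr}) that
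$$0\le\chi(\Delta_{S,k},L)=s\,\frac{k^{n+2}}{(n+2)!}+O(k^{n+1}).$$
So $s\ge0$, which is alternative (1).
\end{proof}

\section{Examples and period maps}

\subsection{Optimality}

If $X$ has a finite morphism to an abelian variety $T$, the homomorphism from $\pi_1(X)$ onto its image in $\pi_1(T)$ is large.

\begin{ex}
Let $X\to T$ be a cyclic cover of degree $d\ge2$ of an abelian variety of dimension $n$, totally branched along a smooth ample divisor. Let $E\subset X$ be the reduced ramification divisor. The exact sequence
$$0\To\cO_X^{\oplus n}\To\Omega\To\cO_{(d-1)E}(-E)\To0$$
gives $c(\Omega)=(1-E)/(1-dE)$. Thus
$$K=(d-1)E,\qquad c_2(X)=d(d-1)E^2=\frac d{d-1}K^2 .$$
For $d=2$, equality holds in Theorem \ref{t1}. In that case $\Omega|_E$ has the quotient $K^{-1}|_E$, so the twist in Theorem \ref{t3} cannot be replaced by $tK$ with $t<1$.

For every $d$, alternative (1) of Theorem \ref{t2} fails. Alternative (2) is realized by the identity and a generator of the Galois group.
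\end{ex}

\begin{ex}
A smooth ample divisor in an abelian variety of dimension $n+1$ has $c(\Omega)=1/(1-K)$, hence $c_2=K^2$. By the proof of Corollary \ref{period} below, it does not satisfy alternative (2). The constant in alternative (1) is therefore optimal.
\end{ex}

\begin{ex}
The blow-up of an abelian surface at a point has $K^2=-1$ and $c_2=1$. So Theorem \ref{t1} cannot extend to generically large representations without a minimality assumption.
\end{ex}

\subsection{Period maps}

When a period map is an immersion, the cotangent bundle is nef and $c_2\le c_1^2$ follows. Theorem \ref{t2} shows that generic injectivity can replace this infinitesimal condition.

\begin{cor}\label{period}
Let $X$ be a projective manifold of dimension $n\ge2$. Let $\Phi$ be either a morphism from $X$ to an abelian variety, or the period map $X\to\Gamma\backslash\mathcal D$ of a polarized integral variation of Hodge structure with monodromy group $\Gamma$. If $\Phi$ is finite and generically injective, then
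$$c_2(X)\cdot D_1\cdots D_{n-2}\le K_X^2\cdot D_1\cdots D_{n-2}$$
for all nef divisors $D_i$.
\end{cor}

\begin{proof}
Let $\rho$ be $\Phi_*$ in the first case, and the monodromy representation in the second. Let $R$ be a normal projective variety, and let $f,g:R\to X$ be morphisms which agree at a point $e$ and satisfy $\rho\circ f_*=\rho\circ g_*$ on $\pi_1(R,e)$. Then $\Phi\circ f=\Phi\circ g$. Indeed, in the first case their difference lifts to a vector space, so it is constant, and it vanishes at $e$. In the second case this is the rigidity theorem for variations of Hodge structure \cite[\S7]{Sc}, applied on a resolution of $R$.

Taking $g$ constant, we see that $\Phi$ contracts the image in $X$ of every irreducible compact analytic subset of $Y$. Since $\Phi$ is finite, $\rho$ is large. If $f$ and $g$ are finite and surjective, generic injectivity of $\Phi$ forces $f=g$. This excludes alternative (2) of Theorem \ref{t2}.
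\end{proof}

\end{document}
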